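\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Bartnik's regularity conjecture]
{Bartnik's Regularity Conjecture and Spacelikeness Estimates in Lipschitz Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove a regularity theorem for variational hypersurfaces with bounded
measurable prescribed mean curvature in a spacetime with Lipschitz metric.
If the distributional Ricci curvature is locally bounded below in null
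directions, then such a hypersurface is spacelike and of class $W^{2,q}$,
for all $q<\infty$, outside a union of null curves having no endpoint on it.
The hypothesis holds under the null energy condition, and also for every
$C^{1,1}$ metric. Without it the conclusion fails, even for area maximizers
in stationary metrics of class $C^{1,\alpha}$, with $\alpha<1$ arbitrary.
Thus Bartnik's regularity conjecture of 1988 is false in general and true
under the null energy condition. The main ingredient is an interior bound
for the Lorentz factor that involves neither a derivative of the mean
curvature nor an upper bound for the ambient curvature. It follows from an
integral Bernstein estimate, a comparison graph in a smoothed metric, and a
feedback inequality.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

We study the prescribed mean curvature equation
\begin{equation}\label{eq:main}
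H=F
\end{equation}
for hypersurfaces in a time-oriented Lorentzian manifold $(\mathcal V,g)$ of
dimension $n+1\geqslant3$. Here $F$ is a function on $\mathcal V$, and $H$ is
the trace of the second fundamental form for the future unit normal. In
suitable local coordinates $(x,t)\in\mathbb R^n\times\mathbb R$, with
$\partial_t$ future-directed, a locally Lipschitz metric satisfies
\begin{equation}\label{eq:admissible}
|g_{ab}|\leqslant\Lambda,\qquad \operatorname{Lip}(g_{ab})\leqslant\Lambda,
\qquad g_{tt}\leqslant-\Lambda^{-1},\qquad (g_{ij})\geqslant\Lambda^{-1}I
\end{equation}
for some $\Lambda\geqslant1$, where $i,j$ are spatial indices. We call such a
metric \emph{$\Lambda$-admissible}. Put $\mu\coloneqq|\det g|^{1/2}$ and
\begin{equation}\label{eq:Q}
\begin{split}
Q(x,t,p)&\coloneqq\det\bigl(g_{ij}+g_{it}p_j+g_{jt}p_i+g_{tt}p_ip_j\bigr)\\
&=-\mu^2g^{-1}(\mathrm dt-p\cdot\mathrm dx,\mathrm dt-p\cdot\mathrm dx).
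\end{split}
\end{equation}
A locally Lipschitz function $u$, or its graph, is \emph{weakly spacelike} if
$Q(x,u,\nabla u)\geqslant0$ almost everywhere. It is \emph{spacelike} if
$u\in C^1$ and $Q(x,u,\nabla u)>0$. Its \emph{Lorentz factor} is
\[
W\coloneqq Q(x,u,\nabla u)^{-1/2},
\]
which equals $(1-|\nabla u|^2)^{-1/2}$ in Minkowski space. Formally,
\eqref{eq:main} is the Euler--Lagrange equation of
\[
\mathcal J(u;\Omega)\coloneqq\int_\Omega\left(\sqrt{Q(x,u,\nabla u)}
-\int_0^{u(x)}F\mu\,\mathrm dt\right)\mathrm dx.
\]
We call $M\subset\mathcal V$ a \emph{variational hypersurface} for $F$ if,
near each of its points, it is a weakly spacelike graph that maximizes
$\mathcal J$ on small balls among weakly spacelike graphs with the same
boundary values. The direct method produces such hypersurfaces as soon as
$g$ is continuous and $F$ is bounded. The difficulty is to show that they are
spacelike, since \eqref{eq:main} loses uniform ellipticity as $W\to\infty$.

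In Minkowski space, Cheng and Yau \cite{CY} obtained interior estimates for
constant mean curvature, and Bartnik and Simon \cite{BS} settled the
regularity problem for bounded $F$. Gerhardt \cite{Gerhardt} and Bartnik
\cite{Bartnik1984} proved gradient estimates and existence theorems in curved
spacetimes. Bartnik \cite{Bartnik1988} then showed that a variational
hypersurface is regular away from null geodesics that run through it from
boundary to boundary. His interior estimate depends on second derivatives of
$g$ and first derivatives of $F$. In the same paper he conjectured that the
result persists when $g$ is only Lipschitz and $F$ is only bounded and
measurable. In that setting we take regular to mean spacelike and of class
$C^{1,\alpha}$.

Recent work has concentrated on singular sources rather than on rough
metrics. For unbounded mean curvature in Minkowski space, see Bonheure and
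Iacopetti \cite{BI}, Byeon, Ikoma, Malchiodi, and Mari \cite{BIMM}, and
De Filippis and Mingione \cite{DFM}. Maniscalco and Mari \cite{MM} treat
measure data in spacetimes of dimension three. Lipschitz metrics describe
thin shells and impulsive gravitational waves, and Hawking's singularity
theorem is now known in this class \cite{CGHKS}. We know of no earlier
regularity theorem for variational hypersurfaces in it.

It turns out that the answer to Bartnik's conjecture depends on an energy
condition. The Ricci tensor of a Lipschitz metric has the form
$\partial\Gamma+\Gamma\Gamma$ with $\Gamma\in L^\infty_{\mathrm{loc}}$, so it
is a distribution that acts on compactly supported Lipschitz functions; compare
\cite{GerochTraschen,Graf}. We say that the \emph{null Ricci curvature is at
least $-\Lambda$} on a coordinate domain if
\begin{equation}\label{eq:null-ricci}
\Ric(\ell,\ell)\geqslant-\Lambda|\ell|^2
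\quad\text{in the sense of distributions}
\end{equation}
for every locally defined Lipschitz null vector field $\ell$ there. The norm
is Euclidean. The null energy condition is the case $\Lambda=0$.

Our main result is a regularity theorem under this one-sided bound.

\begin{theorem}\label{thm:main}
Let $n\geqslant2$. Suppose that $g$ is locally Lipschitz, that its null Ricci
curvature is locally bounded below, and that
$F\in L^\infty_{\mathrm{loc}}(\mathcal V)$. Let $M$ be a variational
hypersurface for $F$. Then $M$ is spacelike and of class
$W^{2,q}_{\mathrm{loc}}\cap C^{1,\alpha}_{\mathrm{loc}}$, for all $q<\infty$
and $\alpha<1$, outside a relatively closed set $\Sigma$. This set is a union
of null curves that lie in $M$ and have no endpoint in $M$.
\end{theorem}

The curvature hypothesis is automatic when $g\in C^{1,1}_{\mathrm{loc}}$.
Theorem~\ref{thm:main} rests on the following a priori estimate.

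\begin{theorem}[Interior spacelikeness estimate]\label{thm:estimate}
Let $g$ be a smooth $\Lambda$-admissible metric on $\mathbb R^{n+1}$, and let
$u\in C^\infty(B_2)$ be spacelike with $|H|\leqslant\Lambda W$. Assume
\eqref{eq:null-ricci} on $\{x\in B_1,\ |t-u(x)|<1\}$. Let
$b\in C^2(\overline{B_1})$ satisfy
\begin{equation}\label{eq:cap}
|\nabla^2b|\leqslant\Lambda,\qquad Q(x,u,\nabla b)\geqslant\Lambda^{-1}
\end{equation}
in $B_1$, and suppose that $u<b$ on $\partial B_1$. Then
\[
(u-b)_+^K\,W\leqslant C\qquad\text{in }B_1,
\]
where $K$ and $C$ depend only on $n$ and $\Lambda$.
\end{theorem}

The lower bound \eqref{eq:null-ricci} cannot be dropped. It cannot even be
replaced by an $L^q$ bound for the full curvature tensor.

\begin{theorem}[Failure without the curvature bound]\label{thm:example}
Let $n\geqslant2$, $q<\infty$, and $\alpha<1$. Near the origin of
$\mathbb R^{n+1}$ there is a stationary metric of class
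$W^{2,q}\cap C^{1,\alpha}$ with an area-maximizing $C^1$ graph that contains
no null curve, but whose tangent plane at the origin is null.
\end{theorem}

Theorem~\ref{thm:example} disproves the conjecture as stated, already for
$F=0$. Theorem~\ref{thm:main} proves it under the null energy condition.
Together they show that, in the H\"older scale, $C^{1,1}$ is the exact
regularity at which no curvature assumption is needed.

For spacelike boundary data the set $\Sigma$ is empty.

\begin{corollary}[The Dirichlet problem]\label{cor:dirichlet}
Let $g$ be an admissible metric on $\mathbb R^{n+1}$ whose null Ricci
curvature is locally bounded below, and let $F$ be bounded and measurable.
Let $\Omega$ be a bounded domain, and let $\varphi$ be a Lipschitz function on
$\mathbb R^n$ with $\operatorname{ess\,inf}Q(x,\varphi,\nabla\varphi)>0$. Then
$\mathcal J(\cdot\,;\Omega)$ has a maximizer among weakly spacelike
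$u\in C(\overline\Omega)$ with $u=\varphi$ on $\partial\Omega$. Every
maximizer is spacelike in $\Omega$ and belongs to
$W^{2,q}_{\mathrm{loc}}(\Omega)$ for all $q<\infty$.
\end{corollary}

We now outline the proof of Theorem~\ref{thm:estimate}. Its starting point is
the Bernstein estimate of Ma, Wu, Wu, and Yu \cite[Section~3]{MWWY} for
$H=-u^p$ in Minkowski space. They multiply $W$ by a high power of a cutoff
that depends on both the position and the height. The transverse part of the
second fundamental form then absorbs the errors made by the cutoff. Related
devices appear in \cite{CY,Bartnik1988}, and the use of a time function as
cutoff is Bartnik's. We run this mechanism in integral form, so that, as in
\cite{BS}, the mean curvature is never differentiated.

In a curved spacetime the computation contains two null components of the
Ricci tensor, with weights $W^2$ and $-W^{-2}$. The first is controlled by
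\eqref{eq:null-ricci}. The second has the wrong sign, and a Lipschitz bound on
$g$ gives no control of it. We therefore do not apply the Bernstein estimate
to $u$ itself. If $W$ has size $A$, we smooth the metric at scale $A^{-3}$ and
construct, in the smoothed metric, a graph $v$ within $A^{-14/5}$ of $u$. The
small weight of the bad component gives $v$ a Lorentz factor at most
$A^{4/5}$. Testing the equation for $u$ with $u-v$ then gives a feedback
inequality that gains $A^{-1/5}$ at each step. As in the last part of
\cite{MWWY}, a power gain and a crude polynomial bound close the argument.

Section~\ref{sec:geometric} collects the preliminary facts, and
Section~\ref{sec:identities} derives two differential inequalities for
$\log W$. The Bernstein estimate is proved in Section~\ref{sec:bernstein},
and the comparison graph is constructed in Section~\ref{sec:comparison}.
Section~\ref{sec:estimate} proves Theorem~\ref{thm:estimate}.
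Section~\ref{sec:regularity} proves Theorem~\ref{thm:main},
Corollary~\ref{cor:dirichlet}, and Theorem~\ref{thm:example}.

\section{Geometric preliminaries and smoothing}\label{sec:geometric}

Unless stated otherwise, $c,C>0$ depend only on $n$ and $\Lambda$, and $O(f)$
denotes a quantity bounded by $Cf$. The symbols $\nabla$ and $\dv$ are
Euclidean. We write $\mathbb T\coloneqq\mathbb R^n/(10\mathbb Z)^n$.

The class of $\Lambda$-admissible metrics is convex, is closed under
mollification, and contains the Minkowski metric. For such a metric,
$(g^{ij})$ is the inverse of $(g_{ij}-g_{it}g_{jt}/g_{tt})$. Hence $Q$ is a
uniformly concave quadratic polynomial in $p$. Also $Q(x,t,0)\geqslant c$ and
$c\leqslant\mu\leqslant C$. It follows that weakly spacelike functions satisfy
$|\nabla u|\leqslant C$ and $W\geqslant c$.

The matrix in \eqref{eq:Q} is at least $\Lambda^{-1}$ on $p^\perp$, so $n-1$
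of its eigenvalues are at least $\Lambda^{-1}$. Thus it is positive definite
exactly when $Q>0$. Moreover, if $Q^\sigma$ corresponds to
$g+\sigma\,\mathrm dx^2$ with $\sigma\geqslant0$, then
\begin{equation}\label{eq:narrow}
Q^\sigma\geqslant Q+c\sigma\qquad\text{on }\{Q\geqslant0\}.
\end{equation}

\subsection{Smooth graphs}

Let $g$ be smooth, with connection $\mathrm D$, and let $M$ be the graph of a
smooth spacelike function $u$. Denote by $\bar g$ the induced metric, by
$\bar\nabla$ its connection, and by $\nu$ the future unit normal. The shape
operator is $hU\coloneqq\mathrm D_U\nu$, and $H=\tr h$. Tensors on $M$ are
measured with $\bar g$. Since $\bar g\leqslant CI$ and $\det\bar g=W^{-2}$,
\begin{equation}\label{eq:gradients}
\mathrm dV_{\bar g}=W^{-1}\mathrm dx,\qquad
c|\nabla f|\leqslant|\bar\nabla f|\leqslant CW|\nabla f|.
\end{equation}

Set $T\coloneqq\mu^{-1}\partial_t$. Since
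$\nu=-\mu W(\mathrm dt-\mathrm du)^\sharp$, we have $W=-\langle\nu,T\rangle$.
Therefore
\[
\xi\coloneqq\nu-W^{-1}T
\]
is tangent to $M$. At a given point, choose an orthonormal frame
$E_0,\ldots,E_n$, with $E_0$ a positive multiple of $T$, and
$\theta\geqslant0$ such that
\begin{equation}\label{eq:boost}
\nu=\cosh\theta\,E_0+\sinh\theta\,E_1,\qquad
e_1\coloneqq\sinh\theta\,E_0+\cosh\theta\,E_1.
\end{equation}
Together with $e_\alpha\coloneqq E_\alpha$, $2\leqslant\alpha\leqslant n$, the
vector $e_1$ forms an orthonormal basis of the tangent space. The $E_a$ have
Euclidean length at most $C$, and $cW\leqslant e^\theta\leqslant CW$. So $\nu$
and all unit tangent vectors have Euclidean length $O(W)$. Finally,
$\xi=\tanh\theta\,e_1$, and in particular $|\xi|<1$.

\begin{lemma}\label{lem:flux}
The flux $X\coloneqq-(\partial_p\sqrt Q)(x,u,\nabla u)$ satisfies
\begin{gather}
|X|\leqslant CW,\qquad |X\cdot\nabla f|\leqslant C|\bar\nabla f|,\qquad
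\dv X=\mu H+O(W),\label{eq:flux}\\
X\cdot(\nabla u-p)\geqslant\frac W2\bigl(Q(x,u,p)-W^{-2}\bigr)
\qquad\text{for all }p\in\mathbb R^n.\label{eq:concavity}
\end{gather}
\end{lemma}

\begin{proof}
We have $X=-\frac W2\partial_pQ$. This gives the first bound, and
\eqref{eq:concavity} is the concavity of $Q$. By \eqref{eq:Q},
$X^i=\mu\nu^i=\mu\xi^i$, so $X\cdot\nabla f=\mu\langle\xi,\bar\nabla f\rangle$.
The first variation of area in the direction $\partial_t$ gives
$\mu H=\dv X+\partial_t\sqrt Q$, and
$\partial_t\sqrt Q=\frac W2\partial_tQ=O(W)$.
\end{proof}

\subsection{Weakly spacelike graphs}

A causal, or null, curve is a nonconstant locally Lipschitz curve whose
tangent is future causal, or future null, almost everywhere. Define
\[
\mathcal N(x,t,e)\coloneqq\max\{p\cdot e:Q(x,t,p)\geqslant0\}.
\]
This function is continuous, convex in $e$, and comparable to $|e|$. By
duality of cones, a nonzero vector $(e,s)$ is future causal exactly when
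$s\geqslant\mathcal N(x,t,e)$, with equality for null vectors.

\begin{lemma}\label{lem:weak}
Let $g$ be admissible.
\begin{enumerate}
\item If $f$ is weakly spacelike, then
$(f\circ x)'\leqslant\mathcal N(x,f(x),x')$ almost everywhere along every
Lipschitz curve $x(s)$ in its domain.
\item If $\operatorname{ess\,inf}Q(x,f,\nabla f)>0$, then no causal curve over
the domain of $f$ joins two points of its graph.
\item Let $g_j\to g$ uniformly, with $g_j$ uniformly admissible. Let $f_j$ be
weakly spacelike for $g_j$, and let $f_j\to f$ uniformly on a bounded domain.
Then $f$ is weakly spacelike for $g$, and its area is at least the upper limit
of the areas of the $f_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\mathcal K(x)\coloneqq\{p:Q(x,f(x),p)\geqslant0\}$ are convex and
depend continuously on $x$. The gradients of the mollifications of $f$
therefore lie within $o(1)$ of $\mathcal K(x)$. Integrating along the curve
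and passing to the limit proves (1).

In (2) we have $\nabla f\in(1-2\sigma)\mathcal K(x)$ for some $\sigma>0$. Along
a causal curve, the same argument gives $(f\circ x)'\leqslant(1-\sigma)t'$
wherever $|t-f(x)|$ is small. Thus $t-f(x)$ is strictly increasing near its
zeros, and it vanishes at most once.

For (3), fix $\sigma>0$. For large $j$,
\[
Q(x,f,\nabla f_j)+\sigma\geqslant Q_j(x,f_j,\nabla f_j)\geqslant0.
\]
Now use the weak convergence of $\nabla f_j$ and the concavity of
$\sqrt{Q+\sigma}$ on its convex domain, and let $\sigma\to0$.
\end{proof}

We use Bartnik's theorem only for smooth data.

\begin{theorem}[{Bartnik \cite{Bartnik1988}}]\label{thm:bartnik}
If $g$ and $F$ are smooth, then a variational hypersurface $M$ for $F$ is
smooth and spacelike, with $H=F$, outside a union of null geodesics that lie
in $M$ and have no endpoint in $M$.
\end{theorem}

\subsection{Smoothing the metric}

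Let $\varrho_\varepsilon\geqslant0$ be a standard mollifier on
$\mathbb R^{n+1}$, and put $g_\varepsilon\coloneqq g*\varrho_\varepsilon$. The
next lemma is a null version of the commutator estimates in
\cite{Graf,CGHKS}.

\begin{lemma}\label{lem:smoothing}
Let $g$ be $\Lambda$-admissible and satisfy \eqref{eq:null-ricci} on the ball
of radius $2\varepsilon$ about $z\in\mathbb R^{n+1}$. Let
$g'\coloneqq g_\varepsilon+\sigma\,\mathrm dx^2$ with a constant
$0\leqslant\sigma\leqslant C_0\varepsilon$. If $\varepsilon\leqslant c$, then
at $z$
\[
|\Ric[g']|\leqslant C\varepsilon^{-1},\qquad
\Ric[g'](\ell,\ell)\geqslant-C|\ell|^2\quad\text{for all $g'$-null }\ell.
\]
Here $c$ and $C$ may also depend on $C_0$.
\end{lemma}

\begin{proof}
The first bound follows from $|\partial g'|\leqslant C$ and
$|\partial^2g'|\leqslant C/\varepsilon$. Let $\ell$ be null for $g'(z)$ with
$|\ell|=1$. On the ball, $g(\ell,\ell)=O(\varepsilon)$ and
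$|g(\ell,\partial_t)|\geqslant c$. Solving a quadratic equation, we find a
$g$-null field $\widetilde\ell=\ell+s\,\partial_t$ with
$|s|\leqslant C\varepsilon$ and $\operatorname{Lip}(s)\leqslant C$.

Test \eqref{eq:null-ricci} for $\widetilde\ell$ with
$\varrho_\varepsilon(z-\cdot)$. After integration by parts, all terms in
which the mollifier is not differentiated are $O(1)$. Since
$\int|\partial\varrho_\varepsilon|\leqslant C/\varepsilon$, replacing
$\widetilde\ell$ by $\ell$ in the other terms also costs $O(1)$. Hence
\[
\bigl(\Gamma^c_{ab}*\partial_c\varrho_\varepsilon
-\Gamma^c_{cb}*\partial_a\varrho_\varepsilon\bigr)(z)\,\ell^a\ell^b
\geqslant-C.
\]
For the same reason, the factor $g^{-1}$ in $\Gamma$ may be replaced by
$g'(z)^{-1}$. The left side then becomes the second-order part of
$\Ric[g'](\ell,\ell)$ at $z$. The remaining part is quadratic in
$\partial g'$, and so it is bounded.
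\end{proof}

\section{Two differential inequalities}\label{sec:identities}

In this section $g$ is smooth and $\Lambda$-admissible, and $u$ is smooth and
spacelike with $|H|\leqslant\Lambda W$. The constants do not depend on second
derivatives of $g$.

\begin{proposition}\label{prop:inequalities}
There are smooth vector fields $Y,Y'$ on $M$, with $|Y|\leqslant CW$ and
$|Y'|\leqslant CW^2$, such that
\begin{align}
\dv_{\bar g}(\bar\nabla\log W+Y)
&\geqslant\frac1{8n}|\bar\nabla\log W|^2+\Ric(\nu,\xi)-CW^2,
\label{eq:fine}\\
\dv_{\bar g}(\bar\nabla\log W+Y')&\geqslant-CW^4.\label{eq:rough}
\end{align}
\end{proposition}

\begin{proof}
For a unit tangent vector $U$, the vector $\mathrm D_UT$ has Euclidean length
$O(W)$. Its components in the frame $\nu,e_1,\ldots,e_n$ are therefore
$O(W^2)$. Differentiating $W=-\langle\nu,T\rangle$ and $\xi=\nu-T/W$ gives
\begin{equation}\label{eq:first-derivatives}
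\bar\nabla\log W=h\xi+O(W),\qquad
\bar\nabla_U\xi=hU-\langle h\xi,U\rangle\xi+O(W).
\end{equation}
Define $Y$ by $h\xi-H\xi=\bar\nabla\log W+Y$. Then $|Y|\leqslant CW$. The
Codazzi equation $\dv_{\bar g}h-\mathrm dH=\Ric(\nu,\cdot)$ yields
\begin{align*}
\dv_{\bar g}(h\xi-H\xi)
&=\Ric(\nu,\xi)+\langle h-HI,\bar\nabla\xi\rangle\\
&=\Ric(\nu,\xi)+|h|^2-|h\xi|^2+O(W|h|+W^2).
\end{align*}
The trace identity gives
$h_{11}^2\leqslant2H^2+2(n-1)\sum_{\alpha,\beta\geqslant2}h_{\alpha\beta}^2$.
Since $|h\xi|\leqslant|he_1|$, it follows that
\[
|h|^2-|h\xi|^2\geqslant\sum_{\alpha\geqslant2}h_{1\alpha}^2
+\sum_{\alpha,\beta\geqslant2}h_{\alpha\beta}^2
\geqslant\frac{|h|^2}{2n}-\frac{H^2}n.
\]
By Young's inequality,
\begin{equation}\label{eq:with-h}
\dv_{\bar g}(\bar\nabla\log W+Y)\geqslant\frac{|h|^2}{4n}+\Ric(\nu,\xi)-CW^2.
\end{equation}
Together with \eqref{eq:first-derivatives}, this proves \eqref{eq:fine}.

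To prove \eqref{eq:rough}, we write the Ricci term as a divergence. Apply the
Gram--Schmidt process to $\partial_t,\partial_1,\ldots,\partial_n$, and let
$\mathrm D^0$ be the flat connection for which the resulting frame is
parallel. Then $\omega\coloneqq\mathrm D-\mathrm D^0$ is a one-form with
values in $g$-skew endomorphisms, and its coordinate components are bounded by
$C$.

A skew endomorphism $S$ of Euclidean norm one has components $O(W)$ in the
frame $\nu,e_1,\ldots,e_n$. Indeed, only $\nu$ and $e_1$ can be long, and
$\langle S\nu,e_1\rangle=\langle SE_0,E_1\rangle$ by \eqref{eq:boost}. Hence,
for a unit tangent vector $U$, the components of $\omega(U)$ in this frame
are $O(W^2)$. In particular, $kU\coloneqq\omega(U)\nu$ defines an endomorphism
of $TM$ with $|k|\leqslant CW^2$.

Since $\mathrm D^0$ is flat, the curvature of $\mathrm D$ is
$R(U,V)=(\mathrm d^{\mathrm D}\omega)(U,V)-[\omega(U),\omega(V)]$. Moreover,
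\[
(\bar\nabla_Uk)V-(\bar\nabla_Vk)U
=(\mathrm d^{\mathrm D}\omega)(U,V)\nu
+\bigl(\omega(V)hU-\omega(U)hV\bigr)^\top.
\]
Thus, for tangent vectors $U,V$ of length at most one,
\[
R(U,V)\nu=(\bar\nabla_Uk)V-(\bar\nabla_Vk)U+O(W^2|h|+W^4).
\]
Take $V=\xi$ and trace in $U$. Since $|\bar\nabla\xi|\leqslant C(|h|+W)$,
\[
\Ric(\nu,\xi)=\dv_{\bar g}\bigl(k\xi-(\tr k)\xi\bigr)+O(W^2|h|+W^4).
\]
Insert this in \eqref{eq:with-h} and absorb $W^2|h|$. This gives
\eqref{eq:rough} with $Y'\coloneqq Y-k\xi+(\tr k)\xi$.
\end{proof}

\begin{lemma}\label{lem:moser}
For every $m\geqslant0$ and every compactly supported Lipschitz function
$\eta$,
\begin{equation}\label{eq:caccioppoli}
\int\eta^2W^m|\bar\nabla\log W|^2\,\mathrm dx
\leqslant C\int\bigl(\eta^2W^{m+4}+|\nabla\eta|^2W^{m+2}\bigr)\,\mathrm dx.
\end{equation}
If $q\geqslant4n+1$, $r\leqslant1$, and $B_r(y)$ lies in the domain of $u$,
then
\begin{equation}\label{eq:mean-value}
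W(y)^{q-4n}\leqslant C(n,\Lambda,q)\,r^{-2n}\int_{B_r(y)}W^q\,\mathrm dx.
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{eq:rough} by $\eta^2W^{m+1}$, integrate over $M$, and divide
by $m+1$. Young's inequality gives
\[
\int\eta^2W^{m+1}|\bar\nabla\log W|^2\,\mathrm dV_{\bar g}
\leqslant C\int W^{m+1}\bigl(\eta^2W^4+|\bar\nabla\eta|^2\bigr)\,
\mathrm dV_{\bar g},
\]
and \eqref{eq:gradients} turns this into \eqref{eq:caccioppoli}.

Let $\kappa\coloneqq n/(n-1)$. For $m\geqslant1$ and $\eta$ supported in
$B_r(y)$, the Euclidean Sobolev inequality now gives
\[
\left(\int\eta^{2\kappa}W^{\kappa m}\,\mathrm dx\right)^{1/\kappa}
\leqslant Cm^2\int(\eta^2+|\nabla\eta|^2)W^{m+4}\,\mathrm dx.
\]
Put $q_j\coloneqq4n+\kappa^j(q-4n)$, so that $q_{j+1}=\kappa(q_j-4)$. Let
$J_j$ be the integral of $W^{q_j}$ over the ball of radius $(1+2^{-j})r/2$
about $y$. Then $J_{j+1}^{1/\kappa}\leqslant C^{j+1}r^{-2}J_j$. Since
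$\sum_{j\geqslant0}\kappa^{-j}=n$, we obtain
$J_j^{\kappa^{-j}}\leqslant Cr^{-2n}J_0$. Letting $j\to\infty$ proves
\eqref{eq:mean-value}.
\end{proof}

\section{An integral Bernstein estimate}\label{sec:bernstein}

The estimate of this section still depends on the size of the Ricci tensor,
but only through a power close to $1/4$.

\begin{proposition}\label{prop:bernstein}
Let $g$ be smooth and $\Lambda$-admissible on $\mathbb T\times\mathbb R$, and
let $u\in C^\infty(\mathbb T)$ be spacelike. Let $\Omega\subset\mathbb T$ be
open, possibly all of $\mathbb T$. Let
$b\in C^2(\Omega)\cap C(\overline\Omega)$ satisfy \eqref{eq:cap} in $\Omega$,
and assume that $\tau\coloneqq u-b$ satisfies $0<\tau\leqslant\Lambda$ in
$\Omega$ and $\tau=0$ on $\partial\Omega$. Suppose that, on the graph over
$\Omega$,
\[
|H|\leqslant\Lambda W,\qquad |\Ric|\leqslant L^4,\qquad
\Ric(\ell,\ell)\geqslant-\Lambda|\ell|^2\quad\text{for null }\ell,
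\]
where $L\geqslant1$. Then $\tau^NW\leqslant CL^{31/30}$ in $\Omega$ for some
$N=N(n,\Lambda)\geqslant1$.
\end{proposition}

\begin{proof}
Put $\ell_\pm\coloneqq E_0\pm E_1$. By \eqref{eq:boost},
$\nu\pm e_1=e^{\pm\theta}\ell_\pm$, and so
\begin{equation}\label{eq:two-components}
\begin{split}
\Ric(\nu,\xi)&=\frac{\tanh\theta}4
\bigl(e^{2\theta}\Ric(\ell_+,\ell_+)-e^{-2\theta}\Ric(\ell_-,\ell_-)\bigr)\\
&\geqslant-CW^2-CL^4W^{-2}.
\end{split}
\end{equation}

\paragraph{The cutoff terms.}
The function $\tau$ is the restriction to $M$ of $t-b(x)$, whose gradient and
covariant Hessian have bounded coordinate components. Hence
$|\Delta_{\bar g}\tau|\leqslant CW^2+CW|H|\leqslant CW^2$. Taking $p=\nabla b$
in \eqref{eq:concavity} gives $X\cdot\nabla\tau\geqslant cW-C$. By
\eqref{eq:flux} and \eqref{eq:gradients},
\[
cW^2-C\leqslant|\bar\nabla\tau|^2\leqslant CW^2,\qquad
\Delta_{\bar g}\log\tau\geqslant-CW^2\tau^{-2}.
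\]
Consider $G\coloneqq\tau^\vartheta W$, where $\vartheta\geqslant1$ will be
large. Then
\[
|\bar\nabla\log W|^2\geqslant
\frac{\vartheta^2}{2\tau^2}|\bar\nabla\tau|^2-|\bar\nabla\log G|^2.
\]
Combining these estimates with \eqref{eq:fine} and
\eqref{eq:two-components}, we find
\begin{equation}\label{eq:log-G}
\begin{split}
\dv_{\bar g}(\bar\nabla\log G+Y)\geqslant{}&
(c\vartheta^2-C\vartheta)\frac{W^2}{\tau^2}-|\bar\nabla\log G|^2\\
&-\frac{C\vartheta^2}{\tau^2}-\frac{CL^4}{W^2}.
\end{split}
\end{equation}

\paragraph{Integration.}
Let $q\coloneqq140n$ and $m\coloneqq q-1$. Multiply \eqref{eq:log-G} by $G^m$
and integrate over the graph above $\Omega$. There is no boundary term,
because $G^m$ vanishes to high order in $\tau$. The left side equals
\[
-m\int G^m\bigl(|\bar\nabla\log G|^2
+\langle Y,\bar\nabla\log G\rangle\bigr)\,\mathrm dV_{\bar g},
\]
which is at most
$\int G^m\bigl(CmW^2-\frac m2|\bar\nabla\log G|^2\bigr)\,\mathrm dV_{\bar g}$.
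Since $m\geqslant2$ and $\tau\leqslant\Lambda$, we may fix
$\vartheta=\vartheta(n,\Lambda)$ so large that
\[
\int\frac{G^m}{\tau^2}W^2\,\mathrm dV_{\bar g}
\leqslant C\int\frac{G^m}{\tau^2}\left(1+\frac{L^4}{W^2}\right)
\mathrm dV_{\bar g}.
\]
The part of the right side where $W\geqslant C_1L$ is absorbed by the left
side if $C_1$ is large. On the complement, the integrand is at most
$CL^{m+2}$. Therefore
\begin{equation}\label{eq:Lq}
\int_\Omega\tau^{\vartheta m}W^q\,\mathrm dx\leqslant CL^{q+1}.
\end{equation}

For $y\in\Omega$ and $r\coloneqq c\tau(y)$, the ball $B_r(y)$ lies in
$\Omega$, and $\tau\geqslant\tau(y)/2$ on it. By \eqref{eq:mean-value} and
\eqref{eq:Lq},
\[
W(y)^{q-4n}\leqslant C\tau(y)^{-2n-\vartheta m}L^{q+1}.
\]
Since $(q+1)/(q-4n)\leqslant31/30$, the proposition follows.
\end{proof}

\section{A comparison graph}\label{sec:comparison}

When two graphs occur, a subscript indicates the one to which $W$, $H$, and
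$X$ refer. We first solve a penalized equation. Working on $\mathbb T$ avoids
boundary estimates.

\begin{lemma}\label{lem:existence}
Let $g$ be smooth and $\Lambda$-admissible on $\mathbb T\times\mathbb R$. Let
$u,P\in C^\infty(\mathbb T)$ with $P\geqslant0$, let
$0<\varepsilon\leqslant1$, and let $\lambda\geqslant\lambda_0(n,\Lambda)$. Then
\begin{equation}\label{eq:penalized}
H_v=\lambda(W_v+P)\tanh\frac{v-u}\varepsilon
\end{equation}
has a smooth spacelike solution on $\mathbb T$ with $|v|\leqslant\max|u|+1$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, consider \eqref{eq:penalized} with $su$ in place of $u$ and
with the metric $sg+(1-s)(\mathrm dx^2-\mathrm dt^2)$. Write it as
$a_s^{ij}(x,v,\nabla v)v_{ij}=f_s(x,v,\nabla v)$. The matrix
$a_s=-\partial_p^2\sqrt{Q_s}$ is positive definite where $Q_s>0$.

Let $v$ be a smooth spacelike solution. At a maximum point of $v$ we have
$H_v\leqslant C$. For large $\lambda_0$ this forces $v-su<\varepsilon$ there.
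The minimum is treated in the same way, so $|v|\leqslant\max|u|+1$.
Proposition~\ref{prop:bernstein}, with $\Omega=\mathbb T$ and $b$ constant,
then bounds $W_v$ in terms of the smooth data, uniformly in $s$. The equation
is thus uniformly elliptic. The H\"older gradient estimate and Schauder theory
\cite[Chapters~6 and~13]{GT} bound $v$ in $C^2$.

Consequently, for large $R$, all solutions $(s,v)$ lie in the relatively open
set
\[
\mathcal O\coloneqq\bigl\{(s,v)\in[0,1]\times C^{1,1/2}(\mathbb T):
\|v\|<R,\ \min Q_s(x,v,\nabla v)>R^{-1}\bigr\}.
\]
For $(s,v)\in\overline{\mathcal O}$, let $z=\mathcal T_s(v)$ solve
$a_s^{ij}(x,v,\nabla v)z_{ij}-z=f_s(x,v,\nabla v)-v$. This map is continuous
and compact, and its fixed points are smooth solutions. Hence the
Leray--Schauder degree of $I-\mathcal T_s$ on the slices of $\mathcal O$ does
not depend on $s$. For $s=0$, the maximum principle shows that $v=0$ is the
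only solution. Its linearization $\Delta-\lambda(1+P)/\varepsilon$ is
invertible. The degree is therefore $\pm1$, and a solution exists for $s=1$.
\end{proof}

\begin{proposition}\label{prop:comparison}
Let $g$ be smooth and $\Lambda$-admissible on $\mathbb T\times\mathbb R$. Let
$u\in C^\infty(\mathbb T)$ be spacelike, with $W_u\leqslant A$ on $\mathbb T$
and $|H_u|\leqslant\Lambda W_u$ on a compact set $E$. Put
\[
\varepsilon\coloneqq A^{-3},\qquad\delta\coloneqq A^{-14/5}.
\]
If $A\geqslant A_0(n,\Lambda)$, there is $v\in C^\infty(\mathbb T)$, spacelike
for $g_\varepsilon$, such that
\[
|v-u|\leqslant\delta\quad\text{on }\mathbb T,\qquad
|H_v|\leqslant CW_v\quad\text{on }E.
\]
Here $H_v$ and $W_v$ are computed in $g_\varepsilon$.
\end{proposition}

\begin{proof}
After a translation in $t$, we have $|u|\leqslant C$. Choose a smooth
$P\geqslant0$ that vanishes on $E$ and satisfies
$|H_u|\leqslant\Lambda W_u+1+P$ on $\mathbb T$. Let $v$ solve
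\eqref{eq:penalized} in the metric $g_\varepsilon$. We shall fix
$\lambda=\lambda(n,\Lambda)$ below, which gives the bound for $H_v$ on $E$.
Until then, the constants do not depend on $\lambda$. Set $w\coloneqq v-u$.

\paragraph{The difference of the fluxes.}
By \eqref{eq:concavity} with $p=0$, we have
$X_u\cdot\nabla u\geqslant cW_u-C$. By \eqref{eq:flux}, we can thus fix
$a=a(n,\Lambda)>0$ such that
\[
\dv(e^{-au}X_u)\leqslant C(1+P).
\]
Where $w\geqslant\varepsilon$, equation \eqref{eq:penalized} gives
$\dv(e^{-av}X_v)\geqslant c\lambda(W_v+P)-CW_v$. Since $W_v\geqslant c$, for
large $\lambda$ the field $Z\coloneqq e^{-av}X_v-e^{-au}X_u$ satisfies
\begin{equation}\label{eq:div-Z}
\dv Z\geqslant c\lambda W_v\qquad\text{on }\{w\geqslant\varepsilon\}.
\end{equation}

\paragraph{Approximate monotonicity.}
Let $Q_\varepsilon$ correspond to $g_\varepsilon$. For $|p|\leqslant C$,
\begin{equation}\label{eq:Q-difference}
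|Q_\varepsilon(x,v,p)-Q(x,u,p)|\leqslant C(\varepsilon+|w|).
\end{equation}
Let $W_+$ and $W_-$ be the larger and the smaller of $W_u$ and $W_v$. Apply
\eqref{eq:concavity} to $u$ with $p=\nabla v$, and to $v$ with $p=\nabla u$.
Adding the results gives
\[
(X_v-X_u)\cdot\nabla w\geqslant
\tfrac12(W_+-W_-)(W_-^{-2}-W_+^{-2})-C(\varepsilon+|w|)W_+.
\]
Since $Z=e^{-au}(X_v-X_u)+O(|w|W_v)$ and $|\nabla w|\leqslant C$,
\[
Z\cdot\nabla w\geqslant
c(W_+-W_-)(W_-^{-2}-W_+^{-2})-C(\varepsilon+|w|)W_+.
\]
If $W_+\geqslant2W_-$, the first term is at least $cA^{-2}W_+$, because
$W_-\leqslant A$. It then dominates the second term whenever
$|w|\leqslant\delta$ and $A$ is large. If $W_+<2W_-$, we discard the first
term. In both cases,
\begin{equation}\label{eq:monotone}
Z\cdot\nabla w\geqslant-CwW_-
\qquad\text{on }\{\varepsilon\leqslant w\leqslant\delta\}.
\end{equation}

\paragraph{Decay of the level sets.}
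Set $\mathfrak m(s)\coloneqq\int_{\{w>s\}}W_-\,\mathrm dx$. For
$\varepsilon\leqslant s\leqslant\delta/2$, test \eqref{eq:div-Z} with
$\min\{(w-s)_+,s\}$. By \eqref{eq:monotone},
\[
c\lambda s\,\mathfrak m(2s)
\leqslant-\int_{\{s<w<2s\}}Z\cdot\nabla w\,\mathrm dx
\leqslant Cs\,\mathfrak m(s).
\]
Now fix $\lambda$ so large that
$\mathfrak m(2s)\leqslant2^{-20n}\mathfrak m(s)$. Since
$\delta/\varepsilon=A^{1/5}$ and $\mathfrak m(\varepsilon)\leqslant CA$,
iteration gives $\mathfrak m(\delta/2)\leqslant CA^{1-4n}$. If $w>\delta$ at
some point, then the bound $|\nabla w|\leqslant C$ gives
$\mathfrak m(\delta/2)\geqslant c\delta^n=cA^{-14n/5}$. This is impossible for
large $A$. Hence $w\leqslant\delta$. Reversing the direction of time gives
$w\geqslant-\delta$.
\end{proof}

\section{Proof of the spacelikeness estimate}\label{sec:estimate}

We now prove Theorem~\ref{thm:estimate}. Translate $t$ so that $u(0)=0$, and
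put $\tau\coloneqq u-b$ on $\overline{B_1}$. All level sets of $\tau$ are taken
in $B_1$. We have $|\nabla\tau|\leqslant C$ and $\tau\leqslant C$. The number
$K=K(n,\Lambda)\geqslant1$ will be fixed in \eqref{eq:K}, and the constants
before that point do not depend on it.

Let $x_*$ be a maximum point of $\tau_+^KW$. We may assume that the maximum
exceeds one. Set
\[
\tau_0\coloneqq\tau(x_*),\qquad A\coloneqq4^KW(x_*).
\]
Then
\begin{equation}\label{eq:selection}
\tau_0\geqslant A^{-1/K},\qquad W\leqslant A\quad\text{on }\{\tau>\tau_0/4\}.
\end{equation}
It suffices to bound $A$, so we assume that $A$ is large.

\subsection{Extension to the torus}

Choose cutoffs $\chi_1\in C_c^\infty(B_{4/3})$ and
$\chi_2\in C_c^\infty(B_2)$, with values in $[0,1]$, equal to one on $B_1$ and
$B_{4/3}$, respectively. Choose also a smooth $\chi_3:\mathbb T\to[0,1]$ that
vanishes on $\{\tau\geqslant\tau_0/2\}$, equals one outside
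$\{\tau>\tau_0/4\}$, and satisfies
$|\nabla\chi_3|\leqslant C/\tau_0\leqslant CA$. With
$R\coloneqq1+\sup|\nabla(\chi_2u)|\leqslant C$, replace $u$ and $g$ by
\[
\chi_2u\qquad\text{and}\qquad
\chi_1g+(1-\chi_1)(R^2\mathrm dx^2-\mathrm dt^2)
+C_0A^{-2}\chi_3\,\mathrm dx^2.
\]
The new metric is smooth and $C$-admissible on $\mathbb T\times\mathbb R$. The
new graph is spacelike, because a plane that is spacelike for two metrics is
spacelike for their convex combinations. By \eqref{eq:narrow} and
\eqref{eq:selection}, we have $W\leqslant A$ on all of $\mathbb T$ if
$C_0=C_0(n,\Lambda)$ is large. Nothing has changed over $\{\tau>\tau_0/2\}$.

\subsection{The Lorentz factor of the comparison graph}

Let $v$ be given by Proposition~\ref{prop:comparison} with
$E\coloneqq\{\tau\geqslant5\tau_0/8\}$. Since $\tau_0\geqslant A^{-1}$, both
$\varepsilon$ and $\delta$ are much smaller than $\tau_0$. Hence
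\[
\Omega\coloneqq\{x\in B_1:v-b>3\tau_0/4\}\subset E,
\]
and the $2\varepsilon$-neighborhood of the graph of $v$ over $\Omega$ lies in
the region where the metric is unchanged and \eqref{eq:null-ricci} holds. By
Lemma~\ref{lem:smoothing}, on this graph $g_\varepsilon$ has null Ricci
curvature at least $-C$, and $|\Ric[g_\varepsilon]|\leqslant CA^3$. By
\eqref{eq:Q-difference}, we also have
$Q_\varepsilon(x,v,\nabla b)\geqslant(2\Lambda)^{-1}$ in $\Omega$.

Proposition~\ref{prop:bernstein} therefore applies to $v$, $g_\varepsilon$, and
$b+3\tau_0/4$, with $L=CA^{3/4}$. Let $N=N(n,\Lambda)$ be the resulting
exponent, and fix
\begin{equation}\label{eq:K}
K\coloneqq50N.
\end{equation}
For $r\coloneqq c\tau_0$, we have $B_r(x_*)\subset\Omega$ and
$v-b-3\tau_0/4\geqslant\tau_0/8$ on this ball. Thus, for large $A$,
\begin{equation}\label{eq:Wv}
W_v\leqslant CA^{1/50}A^{31/40}\leqslant A^{4/5}\qquad\text{on }B_r(x_*).
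\end{equation}

\subsection{The integral feedback}

From now on $W$ and $X$ refer to $u$. By \eqref{eq:Q-difference} and
\eqref{eq:Wv}, we have $Q(x,u,\nabla v)\geqslant\frac12A^{-8/5}$ on
$B_r(x_*)$. Hence \eqref{eq:concavity} gives
\begin{equation}\label{eq:coercive}
W\leqslant2A^{8/5}W^{-1}+4A^{8/5}X\cdot\nabla(u-v)\qquad\text{on }B_r(x_*).
\end{equation}
Let $q\coloneqq35n$. Choose $\eta\in C_c^\infty(B_r(x_*))$ with
$0\leqslant\eta\leqslant1$, $\eta=1$ on $B_{r/2}(x_*)$, and
$|\nabla\eta|\leqslant C/r\leqslant CA$. Define
\[
I_j\coloneqq\int_{B_r(x_*)}\eta^{2j}W^q\,\mathrm dx,\qquad0\leqslant j\leqslant q.
\]
Fix $1\leqslant j\leqslant q$ and put $\psi\coloneqq\eta^{2j}W^{q-1}$. By
\eqref{eq:flux} and \eqref{eq:gradients},
\[
|\dv(\psi X)|\leqslant CA\eta^{2j-1}W^q+C\eta^{2j}W^{q-1}|\bar\nabla\log W|.
\]
Since $W\leqslant A$, inequality \eqref{eq:caccioppoli} with the cutoff
$\eta^j$ gives
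\[
\int\eta^{2j}W^{q-2}|\bar\nabla\log W|^2\,\mathrm dx\leqslant CA^2I_{j-1}.
\]
By the Cauchy--Schwarz inequality,
$\int|\dv(\psi X)|\,\mathrm dx\leqslant CAI_{j-1}$.

Multiply \eqref{eq:coercive} by $\psi$, integrate by parts, and use
$|u-v|\leqslant A^{-14/5}$. This yields
\[
I_j\leqslant2A^{8/5}\int\eta^{2j}W^{q-2}\,\mathrm dx+CA^{-1/5}I_{j-1}.
\]
Young's inequality now gives the feedback inequality
\begin{equation}\label{eq:feedback}
I_j\leqslant CA^{4q/5}+CA^{-1/5}I_{j-1}.
\end{equation}
Starting from $I_0\leqslant CA^q$ and applying \eqref{eq:feedback} $q$ times,
we obtain $I_q\leqslant CA^{4q/5}=CA^{28n}$. Finally, \eqref{eq:mean-value} on
$B_{r/2}(x_*)$ gives
\[
(4^{-K}A)^{31n}=W(x_*)^{q-4n}\leqslant Cr^{-2n}I_q\leqslant CA^{30n}.
\]
Hence $A\leqslant C$, and Theorem~\ref{thm:estimate} is proved. \qed

\section{Proof of the regularity theorem}\label{sec:regularity}

Call a point of $M$ \emph{regular} if $M$ is spacelike and of class $W^{2,q}$,
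for all $q<\infty$, in a neighborhood of it. Let $\Sigma$ be the set of the
other points. It is closed in $M$.

Fix a point of $M$, and take it as the origin of coordinates in which $g$ is
admissible and $M$ is a maximizing graph. Dilate, and cut $g$ off to its value
at the origin far away. We may then assume that $g$ is $\Lambda$-admissible on
$\mathbb R^{n+1}$ and that $M$ is the graph of $u$ over $B_4$, with $u(0)=0$.
We may also assume that $g$ is unchanged, and satisfies
\eqref{eq:null-ricci}, on a ball that contains the $2$-neighborhoods of all
the graphs below. Since $F$ is bounded, after enlarging $\Lambda$ we have
\begin{equation}\label{eq:almost-maximal}
\int_{B_3}\sqrt{Q(x,f,\nabla f)}\,\mathrm dx
\leqslant\int_{B_3}\Bigl(\sqrt{Q(x,u,\nabla u)}+\Lambda|f-u|\Bigr)\,\mathrm dx
\end{equation}
for every weakly spacelike $f$ with $f=u$ on $\partial B_3$.

\subsection{Approximation by smooth graphs}

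Maximizers need not be unique. We single out $u$ by a penalization, as in the
selection principle of \cite{CL}. Let $\varepsilon_j\to0$ and
$g_j\coloneqq g_{\varepsilon_j}+C_0\varepsilon_j\,\mathrm dx^2$. If $C_0$ is
large, the metric induced by $g_j$ on the graph of $u$ exceeds the one induced
by $g$ by at least $\varepsilon_jI$. Thus
\begin{equation}\label{eq:strict}
Q_j(x,u,\nabla u)\geqslant Q(x,u,\nabla u)+c\varepsilon_j
\qquad\text{a.e. in }B_4.
\end{equation}

\begin{lemma}\label{lem:approximation}
There are functions $u_j\in C^\infty(B_3)$, spacelike for $g_j$, that converge
uniformly to $u$ and have uniformly bounded mean curvatures.
\end{lemma}

\begin{proof}
Choose smooth functions $f_j\to u$ uniformly on $\overline{B_3}$. By
Lemma~\ref{lem:weak}(3), the functional
\[
\int_{B_3}\Bigl(\sqrt{Q_j(x,f,\nabla f)}
-2\Lambda\sqrt{(f-f_j)^2+\varepsilon_j^2}\Bigr)\,\mathrm dx
\]
has a maximizer $u_j$ among the functions that are weakly spacelike for $g_j$
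and equal $u$ on $\partial B_3$. Its graph is a variational hypersurface for
the smooth function
\[
F_j\coloneqq\frac{2\Lambda(t-f_j)}{\mu_j\sqrt{(t-f_j)^2+\varepsilon_j^2}},
\qquad|F_j|\leqslant C.
\]
A null curve in this graph has finite length, because $t'\geqslant c|x'|$ and
$t$ is bounded. If it had no endpoint over $B_3$, it would join two points of
the graph of $u$ over $\partial B_3$. This is excluded by \eqref{eq:strict}
and Lemma~\ref{lem:weak}(2). By Theorem~\ref{thm:bartnik}, $u_j$ is smooth and
spacelike with mean curvature $F_j$.

The $u_j$ are uniformly Lipschitz. Let $f$ be the limit of a subsequence.
Comparing $u_j$ with $u$ and using Lemma~\ref{lem:weak}(3), we obtain
\[
\int_{B_3}\Bigl(\sqrt{Q(x,f,\nabla f)}-2\Lambda|f-u|\Bigr)\,\mathrm dx
\geqslant\int_{B_3}\sqrt{Q(x,u,\nabla u)}\,\mathrm dx.
\]
Together with \eqref{eq:almost-maximal}, this forces $f=u$.
\end{proof}

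\subsection{The cutoff and completion of the proof}

\begin{lemma}\label{lem:regular}
If no null curve in $M$ starts at the origin, then the origin is a regular
point. The same holds if no null curve in $M$ ends there.
\end{lemma}

\begin{proof}
By time reversal it suffices to prove the first statement. For
$y\in\overline{B_2}$, let
\[
d(y)\coloneqq\inf\int\mathcal N(x,u(x),x')\,\mathrm ds,
\]
where the infimum is over Lipschitz curves in $\overline{B_2}$ from $0$ to
$y$. It is attained, by compactness and convexity. Lemma~\ref{lem:weak}(1)
gives $u\leqslant d$. If equality held at some $y\neq0$, a minimizing curve
would lift to a null curve in $M$ starting at the origin. Hence $u<d$ on
$\partial B_1$.

The function $d$ is Lipschitz. At its points of differentiability,
$\nabla d\cdot e\leqslant\mathcal N(x,u,e)$ for all $e$, which means that
$Q(x,u,\nabla d)\geqslant0$. By concavity,
$Q(x,u,(1-\sigma)\nabla d)\geqslant c\sigma$ for $0<\sigma<1$. Fix $\sigma$ so
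small that $u<(1-\sigma)d-\sigma$ on $\partial B_1$. A sufficiently fine
mollification $b$ of $(1-\sigma)d-\sigma$ then satisfies
\[
b(0)<u(0),\qquad u<b\ \text{ on }\partial B_1,\qquad
Q(x,u,\nabla b)\geqslant c\sigma/2\ \text{ in }B_1.
\]
For large $j$, the same properties hold for $u_j$ and $g_j$, with $c\sigma/4$
in place of $c\sigma/2$. By Lemma~\ref{lem:smoothing}, the null Ricci
curvatures of the $g_j$ are uniformly bounded below near these graphs. Thus
Theorem~\ref{thm:estimate} applies with a constant independent of $j$. It
shows that $W_{u_j}$ is uniformly bounded on a fixed ball about the origin.

On this ball the equations for $u_j$ are uniformly elliptic. By
\eqref{eq:flux}, the divergences of the fluxes are uniformly bounded. Since
the $g_j$ are uniformly Lipschitz, each first derivative $z$ of $u_j$ solves
an equation $\dv(a\nabla z)=\dv\mathbf f$, with $a$ uniformly elliptic and
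$\mathbf f$ uniformly bounded. The De Giorgi--Nash estimate
\cite[Theorem~8.24]{GT} gives uniform interior H\"older bounds for
$\nabla u_j$. In nondivergence form, the equations then have equicontinuous
leading coefficients and bounded right sides. By \cite[Theorem~9.11]{GT}, the
$u_j$ are bounded in $W^{2,q}$ on a smaller ball, for every $q<\infty$. Hence
$u_j\to u$ in $C^1$ there, and $u$ is spacelike and belongs to $W^{2,q}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A null curve in $M$ cannot meet a regular point, so it lies in $\Sigma$. By
Lemma~\ref{lem:regular}, every $z\in\Sigma$ is the end of one null curve in
$M$ and the start of another. Parametrize null curves by arclength for an
auxiliary Riemannian metric, and use Zorn's lemma to choose a maximal null
curve in $M$ through $z$. An endpoint of this curve in $M$ would belong to the
closed set $\Sigma$, and the curve could be continued past it. So it has no
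endpoint in $M$. The $C^{1,\alpha}$ regularity of $M\setminus\Sigma$ follows
from the Sobolev embedding.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dirichlet}]
The competitors, extended by $\varphi$, are uniformly Lipschitz. A maximizer
therefore exists by Lemma~\ref{lem:weak}(3). As in
Lemma~\ref{lem:approximation}, a null curve in its graph with no endpoint over
$\Omega$ would join two points of the graph of $\varphi$. This contradicts
Lemma~\ref{lem:weak}(2). Hence $\Sigma=\varnothing$.
\end{proof}

\begin{remark}
For a Lipschitz metric and a measurable $F$, neither side of \eqref{eq:main}
need have a trace on $M$. Suppose that $F$ is continuous and that $g$ is
differentiable at almost every point of $M\setminus\Sigma$. Then the first
variation of $\mathcal J$ can be computed by dominated convergence, and $H=F$
almost everywhere on $M\setminus\Sigma$. This covers $C^1$ metrics, and
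piecewise $C^1$ metrics with timelike or null interfaces.
\end{remark}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Fix an integer $k\geqslant1$. Let $\zeta(x_1,x_2)$ be the unique real root of
\[
x_1^{2k}\zeta+\frac{\zeta^{2k+1}}{2k+1}=x_2,
\]
and set
\[
\rho\coloneqq x_1^{2k}+\zeta^{2k},\qquad
\phi\coloneqq2kx_1^{2k-1}
\left(\frac{x_1^{2k}\zeta^2}2+\frac{\zeta^{2k+2}}{2k+2}\right).
\]
These functions are continuous on $\mathbb R^n$ and smooth outside
$S\coloneqq\{x_1=x_2=0\}$. With subscripts denoting derivatives,
\begin{equation}\label{eq:example-derivatives}
\phi_2=2kx_1^{2k-1}\zeta,\qquad\zeta_2=\frac1\rho,\qquad
\zeta_1=-\frac{\phi_2}\rho.
\end{equation}
Define
\begin{equation}\label{eq:example-Q}
Q(x,p)\coloneqq1+\phi_2^2+\rho^2-(p_1-\phi_1)^2-p_2^2-\cdots-p_n^2.
\end{equation}

\paragraph{The metric.}
Under the dilations $(x_1,x_2)\mapsto(sx_1,s^{2k+1}x_2)$, the function $\zeta$
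is homogeneous of degree one, and $\phi_1$, $\phi_2^2$, $\rho^2$ are
homogeneous of degree $4k$. The first derivatives of these three functions
have degree at least $2k-1$, so they extend continuously to $S$. Their second
derivatives have degree at least $-2$. Put
$\mathfrak r\coloneqq|x_1|+|x_2|^{1/(2k+1)}$. The planar set
$\{\mathfrak r<s\}$ has area proportional to $s^{2k+2}$. Hence the three
functions belong to $C^1\cap W^{2,k}_{\mathrm{loc}}$. For large $k$ they belong
to $W^{2,q}_{\mathrm{loc}}\cap C^{1,\alpha}_{\mathrm{loc}}$.

Write $Q=-\Gamma(\mathrm dt-p\cdot\mathrm dx,\mathrm dt-p\cdot\mathrm dx)$ with
a symmetric matrix $\Gamma(x)$. At the origin $\Gamma$ is the Minkowski
matrix. Near the origin, define
\[
g\coloneqq|\det\Gamma|^{1/n}\,\Gamma^{-1}.
\]
This metric is admissible, is independent of $t$, and has the required
regularity. Since $|\det g|\,g^{-1}=\Gamma$, the function \eqref{eq:example-Q}
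is the one associated with $g$ by \eqref{eq:Q}.

\paragraph{The maximizer.}
Let $u\coloneqq x_1+\phi$, which is of class $C^1$. By \eqref{eq:example-Q} and
\eqref{eq:example-derivatives},
\[
Q(x,\nabla u)=\rho^2,\qquad
X=\rho^{-1}(1,\phi_2,0,\ldots,0)=(\zeta_2,-\zeta_1,0,\ldots,0).
\]
Near the origin, $|\nabla\zeta|$ is bounded by a multiple of
$\mathfrak r^{-2k}$. Thus $\zeta\in W^{1,1}_{\mathrm{loc}}$, and $\dv X=0$ in
the sense of distributions. Let $f$ be weakly spacelike on a small ball $B$,
with $f=u$ on $\partial B$. The concavity of $\sqrt Q$ gives
\[
\int_B\Bigl(\sqrt{Q(x,\nabla f)}-\sqrt{Q(x,\nabla u)}\Bigr)\,\mathrm dx
\leqslant-\int_BX\cdot\nabla(f-u)\,\mathrm dx=0.
\]
So $u$ maximizes area. Its tangent plane is spacelike outside $S$ and null
over $S$, where $\rho=0$. A null curve in the graph would therefore lie over
$S$. But $u=0$ on $S$, whereas $t$ is strictly increasing along a null curve.
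Hence the graph contains no null curve.
\end{proof}

\end{document}
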